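\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\vep}{\varepsilon}
\newcommand{\Leb}{\mathrm{Leb}}
\newcommand{\Diff}{\mathrm{Diff}^\infty_{\mathrm{Leb}}(M)}
\newcommand{\id}{\mathrm{id}}
\newcommand{\dist}{\mathrm{dist}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{maintheorem}{Theorem}
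\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\numberwithin{equation}{section}

\title[Emergence of typical conservative diffeomorphisms]{Emergence and periodic points of typical conservative diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every closed oriented manifold of dimension $n\geqslant 3$ carries an open set of smooth volume preserving diffeomorphisms in which a generic family, with any finite number of parameters, has metric emergence of maximal order $n$ at every parameter. This establishes Berger's conjecture on the typicality of high emergence for this class of systems. We also show that, in the same sense, the number of hyperbolic periodic points typically grows arbitrarily fast.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The statistical behavior of a volume preserving diffeomorphism is recorded by the ergodic decomposition of the volume. In the smooth category this decomposition can be robustly nontrivial. Indeed, C.-Q.~Cheng and Y.-S.~Sun \cite{CS} in dimension three, and M.~Herman (cf.\ \cite{Yoccoz}) and Z.~Xia \cite{Xia} in all dimensions, found open sets of conservative diffeomorphisms whose invariant tori of codimension one fill a set of positive volume. These tori, however, are lined up along a single transverse direction, so their statistics are easy to list. One is thus led to ask how large the whole ergodic decomposition of a typical conservative diffeomorphism may be.

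\smallskip

P.~Berger \cite{Be17} proposed to measure this size by the emergence, which counts the probability measures needed to describe most orbits up to a given precision. He conjectured that super-polynomial emergence is typical in many classes of differentiable systems (see also \cite[Conjecture 2.2]{BeSurvey}). Berger and Bochi \cite{BB} proved that the emergence has maximal order for locally generic surface diffeomorphisms, both area preserving and dissipative. Berger and Turaev \cite{BT} then obtained maximal order at every parameter of generic families of symplectomorphisms with a nondegenerate elliptic point. Beyond surfaces, symplectic and volume preserving dynamics are different classes. To our knowledge, the conjecture has remained open for the latter in every dimension $n\geqslant 3$, even for Baire generic diffeomorphisms without parameters (cf.\ the survey \cite{BeSurvey}). The aim of this work is to settle this case, with the largest possible order and in the strong sense of typicality used in \cite{BT}.

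\subsection{Metric emergence}

Throughout the paper, $M$ is a closed connected Riemannian manifold of dimension $n\geqslant 3$, endowed with a smooth volume form $\Leb$ of total mass one, and we write $d=n-1$. We denote by $\Diff$ the space of smooth diffeomorphisms preserving this form, with the $C^\infty$ topology. Probability measures on $M$ are compared by the Wasserstein distance
$$\mathrm W_1(\mu,\nu)=\sup\Big\{\int\varphi\,d\mu-\int\varphi\,d\nu\colon\ \varphi \text{ is $1$-Lipschitz}\Big\}.$$
Given $f\in\Diff$, the empirical measure $\mathrm e^f(x)=\lim_{j\to+\infty}\frac1j\sum_{i=0}^{j-1}\delta_{f^i(x)}$ exists at almost every point, by Birkhoff's theorem.

\begin{definition}
The \emph{metric emergence} of $f$ at scale $\vep>0$ is the least number $\cE(f)(\vep)=R$ of probability measures $\mu_1,\dots,\mu_R$ satisfying
$$\int_M\min_{1\leqslant i\leqslant R}\mathrm W_1\big(\mathrm e^f(x),\mu_i\big)\,d\Leb(x)\leqslant\vep.$$
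Its \emph{order} is $\limsup_{\vep\to0^+}\frac{\log\log\cE(f)(\vep)}{-\log\vep}$, with the convention $\log\log 1=0$.
\end{definition}

The emergence is bounded by the covering number of the space of all probability measures on $M$. Hence its order never exceeds $n$ (cf.\ \cite[Theorem 1.3]{BB}).

\subsection{Typical families and KAM domains}

Let $\cP$ be a closed manifold of any dimension, possibly a point. By a \emph{family} we mean a collection $(f_a)_{a\in\cP}$ in $\Diff$ such that $(a,x)\mapsto f_a(x)$ is smooth. If $\mathcal U\subset\Diff$ is open, the set $\mathcal U_\cP$ of families with values in $\mathcal U$ is a Baire space for the topology of $C^\infty(\cP\times M,M)$. A property is \emph{Kolmogorov typical} in $\mathcal U$ if, for each $\cP$, it holds at almost every parameter of a generic family in $\mathcal U_\cP$. In our results no parameter will be excluded.

\smallskip

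A vector $\alpha\in\R^d$ is \emph{Diophantine} if there are $c,\sigma>0$ such that $|\langle \ell,\alpha\rangle-j|\geqslant c|\ell|^{-\sigma}$ for all $\ell\in\Z^d\setminus\{0\}$ and $j\in\Z$. A \emph{Diophantine torus of period $p$} of $f$ is a smoothly embedded copy $T\subset M$ of $\T^d=\R^d/\Z^d$ such that $T,\dots,f^{p-1}(T)$ are pairwise disjoint, $f^p(T)=T$, and $f^p|_T$ is smoothly conjugate to the translation by a Diophantine vector.

\begin{definition}\label{def:KAM}
An open set $\cV\subset\Diff$ is a \emph{KAM domain} if there are $p\in\N$, $v>0$ and a smoothly embedded copy $A\subset M$ of $\T^d\times[-1,1]$ such that, for every $f\in\cV$:
\begin{enumerate}
\item[$(K_1)$] the sets $A,\dots,f^{p-1}(A)$ are pairwise disjoint;
\item[$(K_2)$] those Diophantine tori of period $p$ which are graphs in $A$ of $1$-Lipschitz functions $\T^d\to[-\frac12,\frac12]$ cover a set of outer measure greater than $v$.
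\end{enumerate}
The tori in $(K_2)$ are called the \emph{graph tori} of $f$. We denote by $\cK$ the union of all KAM domains.
\end{definition}

\subsection{Main results}

Our first result says that $\cK$ accumulates wherever a Diophantine torus is present, and that the emergence is typically maximal in $\cK$.

\begin{maintheorem}\label{thm:A}
The open set $\cK$ is nonempty. Its closure contains the identity and every element of $\Diff$ that has a Diophantine torus. Moreover, given a closed manifold $\cP$ and a positive function $\gamma$ with $\lim_{\vep\to0^+}\gamma(\vep)=0$, there is a Baire generic subset $\mathfrak R\subset\cK_\cP$ whose families satisfy
$$\limsup_{\vep\to0^+}\,\frac{\log\cE(f_a)(\vep)}{\gamma(\vep)\,\vep^{-n}}=+\infty\qquad\forall\,a\in\cP.$$
In particular, for a generic family in $\cK_\cP$, the emergence of $f_a$ has order $n$ for every $a\in\cP$.
\end{maintheorem}

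The last assertion corresponds to the choice $\gamma(\vep)=1/|\log\vep|$.

\smallskip

V.~Arnold conjectured that, at almost every parameter of a typical smooth family, the number of periodic points grows at most exponentially \cite[Problem 1994-47]{Arnold}. This is known to fail for area preserving and symplectic maps \cite{Asaoka,BT}, for dissipative maps of finite smoothness \cite{Be21}, and for smooth surface endomorphisms \cite{Be26}. For volume preserving diffeomorphisms in dimension three, Kaloshin and Saprykina \cite{KS} proved that super-exponential growth is locally Baire generic. The next theorem refutes the volume preserving version of Arnold's conjecture in every dimension $n\geqslant3$.

\begin{maintheorem}\label{thm:B}
Given a closed manifold $\cP$ and a sequence $(N_q)_{q\in\N}$ of positive integers, a generic family in $\cK_\cP$ has the following property. For every $a\in\cP$ there are infinitely many $q$ such that $f_a$ has at least $N_q$ hyperbolic periodic points of minimal period $q$.
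\end{maintheorem}

Both theorems are deduced from a perturbation result. A \emph{periodic spot} of period $p$ of $f$ is a nonempty open set $U$ on which $f^p=\id$ and such that $U,\dots,f^{p-1}(U)$ are pairwise disjoint.

\begin{maintheorem}\label{thm:C}
Let $(f_a)_{a\in\cP}$ be a family and $Q\subset\cP$ be a compact set such that all the maps $f_a$, $a\in Q$, belong to the same KAM domain. Given $p_0\in\N$, there are families arbitrarily close to $(f_a)_{a\in\cP}$ which have, at every $a\in Q$, a periodic spot of period at least $p_0$.
\end{maintheorem}

The reduction of typicality to the existence of spots follows Berger and Turaev \cite{BT}; see also \cite{GT,Asaoka}. Their proof of the symplectic analogue of Theorem~\ref{thm:C} rests on the fact that a Lagrangian KAM torus persists, with constant frequency, on an open set of parameters. This fails here, since a torus of codimension one has $d\geqslant 2$ frequencies and only one action. For instance, given a curve $\omega\colon\R\to\R^d$, the map $(\theta,r)\mapsto(\theta+\omega(r)+a,r)$ has a torus of prescribed frequency only when $a\in\R^d$ lies on a countable union of curves.

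\smallskip

We overcome this in two steps. In Section~\ref{sec:tubes} we use a different torus on each of many small windows of parameters, and make the family exactly integrable near it. As in Berger's work on sinks \cite{Be16}, such a perturbation is small because the term to be removed is flat in the parameter as well. A volume count keeps the perturbations of overlapping windows apart. In Section~\ref{sec:resonances} we remove the frequencies one at a time. A single action is enough to hold one frequency at a rational value while the parameter varies. At this resonance we turn a parabolic map into a rational rotation, as in \cite{BT}. The corresponding angle then becomes a new action, and the procedure can be repeated. Inside the resulting spots we adapt to dimension $n$ the construction of Berger and Bochi \cite{BB}, which combines Hamming codes with KAM theory.

\section{Preliminaries}

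This section fixes the notation and collects the tools used in the proofs.

\subsection{Exact embeddings}

On $\T^d\times\R$ we use coordinates $(\theta,r)$, the form $\lambda=r\,d\theta_1\wedge\dots\wedge d\theta_d$ and the volume $d\lambda$. Let $I$ be an interval and $F\colon\T^d\times I\to\T^d\times\R$ be an embedding homotopic to the inclusion, with Jacobian $J$. Its \emph{flux} at the level $r$ is
$$\Phi_F(r)=\int_{\T^d\times\{r\}}(F^*\lambda-\lambda).$$
A bar will denote the average over $\theta$. By Stokes' theorem,
\begin{equation}\label{eq:flux}
\Phi_F'(r)=\overline J(r)-1.
\end{equation}
For volume preserving maps the flux is therefore constant, and it is additive under composition. We say that $F$ is \emph{exact} if it preserves the volume and its flux is zero.

\begin{lemma}\label{le:exact}
Suppose that $F\in\Diff$ is represented by such an embedding in a volume preserving chart, with $|\Phi_F|<1$. If $T=\T^d\times\{r\}$ is homologous in $M$ either to zero or to a torus on which $F$ is conjugate to a translation, then $F$ is exact in this chart.
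\end{lemma}

\begin{proof}
There is an $n$-chain $W$ with $\partial W=T-T'$, where $T'$ is either zero or an oriented torus preserved by $F$. Take an $n$-chain $Z$ in the chart with $\partial Z=F(T)-T$, so that the volume of $Z$ is $\Phi_F$. Then $Z+W-F(W)$ is an $n$-cycle of $M$ with volume $\Phi_F$. Hence $\Phi_F$ is an integer, and so it vanishes.
\end{proof}

Every embedded $d$-torus in $M$ has a tubular chart in which the volume is $d\lambda$. Indeed, if the volume has density $w(\theta,t)$ in some tubular chart, it suffices to replace $t$ by $r=\int_0^tw(\theta,t')\,dt'$.

\subsection{Diophantine tori}

Let $\alpha$ be Diophantine and let $R_\alpha$ be the translation of $\theta$ by $\alpha$. If $\varphi$ is smooth with $\overline\varphi=0$, Fourier series show that
\begin{equation}\label{eq:cohom}
u\circ R_\alpha-u=\varphi
\end{equation}
has a unique smooth solution with $\overline u=0$. It depends smoothly on any parameters present in $\varphi$, and $\|u\|_{C^0}\leqslant C\|\varphi\|_{C^{\sigma'}}$ for constants $C,\sigma'$ depending only on $\alpha$.

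It follows that there are $C',\kappa>0$ such that
\begin{equation}\label{eq:dense}
\{\theta+i\alpha\colon 0\leqslant i<L\}\ \text{ is $C'L^{-\kappa}$-dense in $\T^d$}\qquad\forall\,\theta\in\T^d\quad\forall\,L\in\N.
\end{equation}
In fact, by \eqref{eq:cohom}, the Birkhoff averages of length $L$ of a bump function of mean one and width $\delta$ differ from $1$ by $O(\delta^{-d-\sigma'}/L)$. So they are nonzero as soon as $L$ exceeds a constant multiple of $\delta^{-d-\sigma'}$.

\smallskip

The only deep result we need is the KAM theorem for tori of codimension one.

\begin{theorem}[Cheng--Sun, Herman, Xia; cf.\ \cite{CS,Xia,Yoccoz}]\label{thm:KAM}
Let $I$ be a compact interval and $\omega\colon I\to\R^d$ be a smooth curve with $\det(\omega',\omega'',\dots,\omega^{(d)})\neq0$ on $I$. Given $\eta>0$, every exact embedding $F\colon\T^d\times I\to\T^d\times\R$ sufficiently $C^\infty$-close to $(\theta,r)\mapsto(\theta+\omega(r),r)$ has a family of invariant tori such that:
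\begin{enumerate}
\item each torus is the graph of a smooth $\eta$-Lipschitz function $\T^d\to I$, on which $F$ is smoothly conjugate to a Diophantine translation;
\item their union has measure at least $(1-\eta)|I|$.
\end{enumerate}
\end{theorem}

\subsection{Integrable blocks}

The following notion interpolates between integrable annuli and periodic spots.

\begin{definition}\label{def:block}
Let $0\leqslant j\leqslant d$ and let $V\subset\cP$ be open. A \emph{block of rank $j$ and period $p$ over $V$} of the family $(f_a)_{a\in\cP}$ is a smooth family of measure preserving embeddings $\iota_a\colon\T^j\times D\to M$, $a\in V$, where $D\subset\R^{n-j}$ is an open ball, such that:
\begin{enumerate}
\item the sets $f_a^i\big(\iota_a(\T^j\times D)\big)$, $0\leqslant i<p$, are pairwise disjoint;
\item $f_a^p\circ\iota_a(\theta,y)=\iota_a\big(\theta+\omega(a,y),y\big)$ for some smooth map $\omega\colon V\times D\to\R^j$.
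\end{enumerate}
The union of the sets in (1) is the \emph{orbit} of the block at $a$. Finitely many blocks \emph{cover} $Q\subset\cP$ if their sets $V$ cover $Q$ and, for each $a$, the orbits of the blocks defined at $a$ are pairwise disjoint.
\end{definition}

A block of rank zero is a smooth family of periodic spots.

Let $(h_a)$ be a smooth family of volume preserving diffeomorphisms of $\T^j\times D$ such that $h_a(z)=z$ for $(a,z)$ outside a compact subset of $V\times\T^j\times D$. Replacing $f_a$ by $f_a\circ(\iota_a\circ h_a\circ\iota_a^{-1})$, with the last factor extended by the identity, will be called a \emph{perturbation inside the block}. Its effect on the $p^{\rm th}$ iterate in the block is the composition on the right with $h_a$, and it does not affect the other blocks of a covering. It tends to zero if $(h_a)$ tends to the identity with support in a fixed compact set.

\subsection{Codes and boxes}

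The first lemma is the Gilbert--Varshamov bound, which was brought to the study of emergence in \cite{BB}. The second one is a standard step in constructions of Anosov--Katok type \cite{AK}.

\begin{lemma}\label{le:code}
For every large even $N$ there is a collection $\cW$ of at least $e^{N/10}$ subsets of $\{1,\dots,N\}$, each with $N/2$ elements, such that $\#(w\,\triangle\,w')\geqslant N/4$ for all distinct $w,w'\in\cW$.
\end{lemma}

\begin{proof}
Take a maximal collection with the last two properties. There are at least $2^N/(N+1)$ subsets with $N/2$ elements. By Hoeffding's inequality, a Hamming ball of radius $N/4$ contains at most $2^Ne^{-N/8}$ subsets. So $\#\cW\geqslant e^{N/8}/(N+1)$.
\end{proof}

\begin{lemma}\label{le:boxes}
Let $C\subset\R^n$ be an open cube. Consider finitely many closed boxes and two systems of smooth embeddings of these boxes into $C$, preserving volume and orientation, each system having pairwise disjoint images. Then some compactly supported volume preserving diffeomorphism of $C$ carries the first system to the second.
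\end{lemma}

\begin{proof}
Extend the embeddings, still preserving the volume, to slightly larger boxes. The disc theorem \cite[Chapter 8]{Hirsch} gives a compactly supported diffeomorphism $k$ of $C$ that carries one system to the other near the boxes. The form $k^*\Leb-\Leb$ has integral zero, and it is compactly supported in the complement of the first system, which is connected. So it has a compactly supported primitive there. Moser's path method \cite{Moser} then corrects $k$ without changing it on the boxes.
\end{proof}

\section{Proof of Theorem~\ref{thm:C}: from tori to integrable blocks}\label{sec:tubes}

Fix a Riemannian metric on $\cP$. In the first two subsections, $T$ is a Diophantine torus of period $p$ of $f_{a_0}$, and we use normal coordinates on $\cP$ in which $a_0=0$. Choose a volume preserving tubular chart in which $T=\{r=0\}$ and $f_0^p(\theta,0)=(\theta+\alpha,0)$, and let $F_a$ be the expression of $f_a^p$ in it. As $F_0$ has Jacobian one, the $r$-derivative of its last component equals $1$ on $T$. Thus
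\begin{equation}\label{eq:expansion}
F_a(\theta,r)=\big(\theta+\alpha+O(|r|+|a|),\ r+O(r^2+|a|)\big).
\end{equation}
We assume that $F_a$ is exact for every small $a$. If $f_0$ lies in a KAM domain and $T$ is one of its graph tori, this follows from Lemma~\ref{le:exact}, because $T$ is homologous to the graph tori of $f_a$.

\subsection{A normal form in the action and in the parameter}

Let $S_\vep(\theta,\rho)=(\theta,\vep\rho)$ and
$$G_{\vep,b}=S_\vep^{-1}\circ F_{\vep b}\circ S_\vep,\qquad |b|\leqslant3.$$
The last component of $F_a(\theta,r)$ vanishes when $(a,r)=0$. Hence $G$ extends smoothly to $\vep=0$, with
$$G_{0,b}(\theta,\rho)=\big(\theta+\alpha,\ \rho+\langle c(\theta),b\rangle\big)$$
for a smooth map $c$. Each $G_{\vep,b}$ is exact, and so $\overline c=0$.

All the maps below are smooth in $(\vep,b,\theta,\rho)$ on a neighborhood of $\{0\}\times\{|b|\leqslant3\}\times\T^d\times\R$. In particular, they are defined on any given compact range of $\rho$ once $\vep$ is small. We omit $\vep$ and $b$ from the notation, and $O(\vep^N)$ now stands for $\vep^N$ times a smooth map.

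\begin{lemma}\label{le:normal}
For every $N\geqslant1$ there are volume preserving embeddings $\Psi$, homotopic to the inclusion, and maps $L(\theta,\rho)=(\theta+\omega(\vep,b,\rho),\rho)$, with $\omega(0,b,\rho)=\alpha$, such that
$$K:=L^{-1}\circ\Psi^{-1}\circ G\circ\Psi=\id+O(\vep^N).$$
\end{lemma}

\begin{proof}
For $N=1$, solve $u\circ R_\alpha-u=c$ and take $\Psi(\theta,\rho)=(\theta,\rho+\langle u(\theta),b\rangle)$ and $\omega=\alpha$.

Assume the statement for $N$ and write $K=\id+\vep^NX+O(\vep^{N+1})$, where $X=(X_\theta,X_\rho)$ depends on $(b,\theta,\rho)$. By additivity of the flux, $K$ is exact. Looking at the terms of order $\vep^N$ in its Jacobian and in its flux, we get $\operatorname{div}X=0$ and $\overline{X_\rho}=0$. So $\overline X=(\overline{X_\theta},0)$, and this field is divergence free too. Let $Y$ be the solution of
$$Y\circ R_\alpha-Y=X-\overline X,\qquad\overline Y=0.$$
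Its divergence has zero average and is invariant under $R_\alpha$, hence it vanishes. Therefore the time-one map $Z=\id+\vep^NY+O(\vep^{N+1})$ of $\vep^NY$ preserves the volume. Since $L=R_\alpha+O(\vep)$,
$$Z^{-1}\circ L\circ K\circ Z=L+\vep^N(X+Y-Y\circ R_\alpha)+O(\vep^{N+1})=L+\vep^N\,\overline X+O(\vep^{N+1}).$$
So $\Psi\circ Z$ and $\omega+\vep^N\,\overline{X_\theta}$ satisfy the statement for $N+1$.
\end{proof}

\subsection{Removing the remainder}

We now make the family exactly integrable on a window of parameters of size $\vep$.

\begin{proposition}\label{prop:tube}
Fix $s\in\N$. For every small $\vep>0$ there is a family $(h^\vep_a)_{a\in\cP}$ in $\Diff$ such that:
\begin{enumerate}
\item $h_a^\vep(x)=x$ unless $|a|<2\vep$ and $\dist(x,T)<\sqrt\vep$;
\item $(h_a^\vep)_a$ tends to the identity in $C^s(\cP\times M,M)$ as $\vep\to0$;
\item $(f_a\circ h_a^\vep)_a$ has a block of rank $d$ and period $p$ over $\{|a|<\frac32\vep\}$, whose image lies within distance $\sqrt\vep$ of $T$.
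\end{enumerate}
\end{proposition}

\begin{proof}
Apply Lemma~\ref{le:normal} with $N=s+1$. Let $\chi(b,\rho)$ be a smooth function, compactly supported in $\{|b|<2,\ |\rho|<2\}$ and equal to $1$ near $\{|b|\leqslant\frac32,\ |\rho|\leqslant1\}$. For small $\vep$, the map $K^1=\id+\chi\cdot(K-\id)$ is a compactly supported diffeomorphism of $\T^d\times\R$. Let $J$ be its Jacobian and $\Phi$ be its flux. Both $J-1$ and $\Phi$ are $O(\vep^N)$. As $K$ is exact, both vanish at every $(b,\rho)$ near which $\chi\equiv0$ or $\chi\equiv1$. The vector field
$$U=\big(\nabla_\theta\Delta_\theta^{-1}(J-\overline J),\ \Phi\big)$$
has these two properties as well, and $\operatorname{div}U=J-1$ by \eqref{eq:flux}.

Put $J_t=1+t(J-1)$ and let $\phi_t$ be the flow of the time-dependent field $-U/J_t$. Then $\frac{d}{dt}\phi_t^*(J_t\,d\lambda)=0$, so $\widetilde K=K^1\circ\phi_1$ preserves the volume. Moreover $\widetilde K=\id+O(\vep^N)$, the map $\widetilde K$ is the identity outside the support of $\chi$, and $\widetilde K=K$ when $|b|\leqslant\frac32$ and $|\rho|\leqslant1$. With $b=a/\vep$, define
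$$h_a^\vep=S_\vep\circ\Psi\circ\widetilde K^{-1}\circ\Psi^{-1}\circ S_\vep^{-1}$$
and extend it by the identity. Its support lies in $\{|a|<2\vep,\ |r|\leqslant C\vep\}$, which gives (1). Each derivative with respect to $a$ or $r$ costs a factor $\vep^{-1}$. So the $C^s$-distance to the identity is $O(\vep^{N-s})$, and (2) holds.

For small $\vep$, the first $p-1$ iterates of the $\sqrt\vep$-neighborhood of $T$ are disjoint from it and from each other. Hence, in the coordinates $S_\vep\circ\Psi$, the $p^{\rm th}$ iterate of $f_a\circ h_a^\vep$ is $L\circ K\circ\widetilde K^{-1}$. If $|b|\leqslant\frac32$, this map equals $L$ on $\widetilde K(\T^d\times[-1,1])$, a set which contains $\T^d\times[-\frac12,\frac12]$. Thus $\iota_a(\theta,y)=S_\vep\circ\Psi(\theta,y/\vep)$, for $|y|<\vep/2$, is the block required in (3).
\end{proof}

\subsection{Choice of the tori}

From now on in this section, $Q$ and the family are as in Theorem~\ref{thm:C}, and $A,p,v$ are the data of the KAM domain. The next lemma shows that a torus which has already been used obstructs only a small volume of other tori.

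\begin{lemma}\label{le:obstruct}
Let $T$ be a graph torus of $f_{a_0}$, where $a_0\in Q$. For every small $\vep>0$ there is a set of volume at most $|\log\vep|^{-2}$ which contains every graph torus $T'$ of a map $f_a$ such that $\dist(a,a_0)\leqslant4\vep$ and $\dist(T,T')\leqslant2\sqrt\vep$.
\end{lemma}

\begin{proof}
The constants in this proof depend on $a_0$ and $T$, but not on $\vep$, $a$ or $T'$. Take a point $(\theta_0,r_0)\in T'$ with $|r_0|\leqslant C\sqrt\vep$. Its iterates $(\theta_i,r_i)$ by $F_a$ belong to $T'$. By \eqref{eq:expansion} and induction, for $0\leqslant i\leqslant\vep^{-1/4}$ one has
$$|r_i|\leqslant2C\sqrt\vep\qquad\text{and}\qquad\dist(\theta_i,\theta_0+i\alpha)=O(\vep^{1/4}).$$
Together with \eqref{eq:dense}, this gives $\kappa'>0$ such that every point of $T$ lies within $O(\vep^{\kappa'})$ of $T'$. Both tori are graphs in $A$ of $1$-Lipschitz functions, so these functions differ everywhere by $O(\vep^{\kappa'})$. Hence $T'$ lies in a neighborhood of $T$ of volume $O(\vep^{\kappa'})$, which is less than $|\log\vep|^{-2}$ for small $\vep$.
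\end{proof}

\begin{proposition}\label{prop:cover}
There are families arbitrarily close to $(f_a)_{a\in\cP}$ for which $Q$ is covered by finitely many blocks of rank $d$.
\end{proposition}

\begin{proof}
Fix $s\in\N$ and $\eta>0$. Say that a graph torus $T$ of $f_a$, $a\in Q$, is \emph{$\vep$-admissible} if Proposition~\ref{prop:tube} and Lemma~\ref{le:obstruct} apply to $(a,T)$ at the scale $\vep$, and $h^\vep$ is $\eta$-close to the identity in $C^s$. Each graph torus is $\vep$-admissible for all small $\vep$, although the threshold depends on the torus.

Choose $C_\cP$ such that, for all small $\vep$, an $\vep/2$-separated subset of a ball of radius $4\vep$ in $\cP$ has at most $C_\cP$ points. Take $m_0$ so large that this applies to $\vep\leqslant2^{-m_0}$, that $f_a$ belongs to the KAM domain when $\dist(a,Q)\leqslant2^{2-m_0}$, that the $2^{-m_0/2}$-neighborhood of every graph torus lies in $A$, and that
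\begin{equation}\label{eq:sum}
C_\cP\sum_{m\geqslant m_0}(m\log2)^{-2}<v.
\end{equation}
Outer Lebesgue measure is continuous along increasing unions. So, by $(K_2)$, for each $a\in Q$ there is $\vep(a)=2^{-m(a)}$, with $m(a)\geqslant m_0$, such that the $\vep(a)$-admissible tori of $f_a$ cover a set of outer measure greater than $v$.

Cover $Q$ by finitely many balls $B(a,\vep(a)/2)$. Among the centers with a given value $\vep$ of $\vep(a)$, keep a maximal $\vep/2$-separated subset. Let $a_1,\dots,a_l$ be the remaining centers, ordered so that the numbers $\vep_i=\vep(a_i)$ do not increase. The balls $B(a_i,\vep_i)$ cover $Q$.

Call $j<i$ a \emph{neighbor} of $i$ if $B(a_j,2\vep_j)$ meets $B(a_i,2\vep_i)$. In this case $\dist(a_i,a_j)<4\vep_j$. So, for each $m$, the index $i$ has at most $C_\cP$ neighbors with $\vep_j=2^{-m}$. We select inductively an $\vep_i$-admissible torus $T_i$ of $f_{a_i}$ such that
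$$\dist(T_i,T_j)>2\sqrt{\vep_j}\qquad\text{for every neighbor $j$ of $i$.}$$
This is possible because, by Lemma~\ref{le:obstruct} and \eqref{eq:sum}, the graph tori of $f_{a_i}$ that violate one of these inequalities lie in a set of volume less than $v$.

The $l$ families given by Proposition~\ref{prop:tube} have pairwise disjoint supports in $\cP\times A$. Thus their composition $(h_a)_a$ is $\eta$-close to the identity in $C^s$. By $(K_1)$, all the $l$ blocks are blocks of $(f_a\circ h_a)_a$, and their orbits at a common parameter are disjoint. As $s$ and $\eta$ are arbitrary, the proof is complete.
\end{proof}

\section{Proof of Theorem~\ref{thm:C}: from integrable blocks to spots}\label{sec:resonances}

It remains to lower the rank of the blocks while keeping all the parameters covered.

\begin{proposition}\label{prop:rank}
Suppose that a family has a block of rank $j\geqslant1$ over $V$. Let $Q\subset V$ be compact and $p_0\in\N$. After an arbitrarily small perturbation inside the block, $Q$ is covered by finitely many blocks of rank $j-1$ and period at least $p_0$, all contained in the given one.
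\end{proposition}

\begin{proof}
We work in the coordinates of the block, where the $p^{\rm th}$ iterate is $F_a(\theta,y)=(\theta+\omega(a,y),y)$. Write $\theta=(\theta_1,\theta')$, $\omega=(\omega_1,\omega')$ and $y=(y_1,y')$. The variables $\theta'$ or $y'$ may be absent.

\smallskip

\noindent\emph{Step 1: creating a twist.} Let $\zeta\in C^\infty_c(D)$ be equal to $1$ on a closed ball $D_0$. Given $s\in\N$, the function $g(y)=\nu^{-s-1}\zeta(y)\sin(\nu y_1)$ tends to zero in $C^s$ as $\nu\to+\infty$, whereas $\sup_{D_0}|\partial_{y_1}^{s+2}g|$ tends to infinity. On the other hand, $\partial_{y_1}^{s+2}\omega_1$ is bounded on $Q\times D_0$. So, for large $\nu$ and every $a\in Q$, the function $\partial_{y_1}(\omega_1(a,\cdot)+g)$ is not identically zero.

Perturb inside the block by translating $\theta_1$ by $\chi(a)g(y)$, where $\chi\in C_c^\infty(V)$ equals $1$ near $Q$. The block is preserved, and we may now assume that for each $a\in Q$ there is $y\in D$ with $\partial_{y_1}\omega_1(a,y)\neq0$.

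\smallskip

\noindent\emph{Step 2: choosing the resonances.} By the inverse function theorem and compactness, there are finitely many open sets $V_l\subset V$, compact sets $Q_l\subset V_l$ covering $Q$, open intervals $I_l$ and open balls $D_l'\subset\R^{n-j-1}$ such that $y\mapsto(\omega_1(a,y),y')$ has a local inverse on $I_l\times D_l'$, which depends smoothly on $a\in V_l$. Pick pairwise distinct rational numbers $x_l\in I_l$.

The construction for the index $l$ will take place where $\omega_1$ is as close to $x_l$ as we wish. These regions are $F_a$-invariant and pairwise disjoint. Hence it is enough to treat one index, which we omit. Write the chosen rational as $u/q$, in lowest terms, and use $x=\omega_1-u/q$ as a coordinate in the place of $y_1$. The volume then has a positive smooth density $w(a,x,y')$.

\smallskip

\noindent\emph{Step 3: linearizing the resonance.} Let
$$W=\Big\{|\theta_1|<\frac1{4q},\quad|x|<x_0,\quad\theta'\in\T^{j-1},\quad y'\in D'\Big\},$$
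where $x_0<1/(4q^2)$ is small. The sets $F_a^i(W)$, $0\leqslant i<q$, are pairwise disjoint, and $F_a^q$ sends $\theta_1$ to $\theta_1+qx$. Define
$$\xi=x\,\Big(2q\int_0^1t\,w(a,tx,y')\,dt\Big)^{1/2},\qquad\varphi=\frac{w}{\partial_x\xi}\;\theta_1.$$
Since $\xi^2/2=\int_0^xq\,t\,w(a,t,y')\,dt$, we have $\xi\,\partial_x\xi=qxw$ and $\partial_x\xi>0$. The Jacobian of $(\theta_1,x)\mapsto z=(\varphi,\xi)$ is $w$. So the volume is standard in the coordinates $(z,\theta',y')$. Furthermore, $F_a^q$ increases $\varphi$ by $qxw/\partial_x\xi=\xi$. Thus, for $z$ near the origin,
$$F_a^q(\varphi,\xi,\theta',y')=\big(\varphi+\xi,\ \xi,\ \theta'+\Omega(a,\xi,y'),\ y'\big)$$
for some smooth map $\Omega$. The first two components no longer depend on the parameter.

\smallskip

\noindent\emph{Step 4: creating a rational rotation.} Let $\chi(a,y')$ be compactly supported in $V\times D'$ and equal to $1$ near $Q\times\{y_0'\}$, where $y_0'$ is the center of $D'$. Let $\zeta(z)$ be equal to $1$ near the origin, with support so small that $H=\chi\,\zeta\,\varphi^2/2$ is compactly supported in the domain of the previous coordinates. Let $h^\delta$ be the time-$\delta$ map of the divergence free field $\partial_\xi H\,\partial_\varphi-\partial_\varphi H\,\partial_\xi$. We perturb inside the block by $h^\delta$, with
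$$\delta=2-2\cos(2\pi/m),\qquad m\geqslant\max\{p_0,3\}.$$
This perturbation tends to zero as $m\to+\infty$.

For $(a,y')$ near $Q\times\{y_0'\}$ and $z$ near the origin, the new return map $F_a^q\circ h^\delta$ fixes $y'$, translates $\theta'$ by a function of $(a,z,y')$, and acts on $z$ by the matrix
$$\begin{pmatrix}1&1\\0&1\end{pmatrix}\begin{pmatrix}1&0\\-\delta&1\end{pmatrix}.$$
This matrix has determinant $1$ and trace $2\cos(2\pi/m)$, so it is conjugate to a rotation of order $m$. Inside a small invariant ellipse, choose a disc $D_1$ whose $m$ images are pairwise disjoint. After $m$ returns, a point with $z\in D_1$ recovers its coordinates $(z,y')$, while $\theta'$ has been translated by a smooth function of $(a,z,y')$. Restricting $(z,y')$ to a small ball in $D_1\times D'$, centered on $\{y'=y_0'\}$, we obtain a block of rank $j-1$ and period $pqm$ over a neighborhood of $Q$.
\end{proof}

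We can now finish the proof of Theorem~\ref{thm:C}. By Proposition~\ref{prop:cover}, after a small perturbation $Q$ is covered by blocks of rank $d$, over open sets $V_i$. Choose compact sets $Q_i\subset V_i$ that cover $Q$, and apply Proposition~\ref{prop:rank} to each block. Since the orbits of the blocks are disjoint, these perturbations do not interfere, and $Q$ becomes covered by blocks of rank $d-1$. After $d$ such steps we reach the following precise form of the theorem.

\begin{corollary}\label{cor:spots}
Under the assumptions of Theorem~\ref{thm:C}, there are arbitrarily close families for which $Q$ is covered by finitely many blocks of rank zero and period at least $p_0$.
\end{corollary}

\section{Proof of Theorem~\ref{thm:A}}

\subsection{Robust emergence inside a spot}

Let $D\subset\R^n$ be an open ball and $C$ be an open cube, of side $\ell$, whose closure lies in $D$. Embed $\T^d$ in $C$ and take a volume preserving tubular chart $\T^d\times[0,\beta]\to C$, with $0<\beta<(\ell/2)^n$.

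\begin{proposition}\label{prop:emergence}
For every large even $m$ there is a smooth divergence free vector field, compactly supported in $C$, whose flow $g_m^t$ has the following property. Let $f\in\Diff$ and let $\iota\colon D\to M$ be a measure preserving embedding such that the sets $f^i(\iota(D))$, $0\leqslant i<p$, are pairwise disjoint and
$$f^p\circ\iota=\iota\circ g_m^t\qquad\text{for some }t\neq0.$$
Let $\Lambda\geqslant\frac4\ell\,\sup_{\overline C}\|(D\iota)^{-1}\|$. Then $f\in\cK$, and every $f'\in\Diff$ close enough to $f$ satisfies
$$\log\cE(f')\Big(\frac{\beta}{50\,p\,\Lambda\,m}\Big)\geqslant\frac{m^n}{20}.$$
\end{proposition}

\begin{proof}
Put $N=m^n$ and $\eta=1/100$. Let $\cW$ be given by Lemma~\ref{le:code} and $K=\#\cW$. Divide $C$ into cubes $C_1,\dots,C_N$ of side $\ell/m$, and let $C_i'\subset C_i$ be the concentric cube of half that side.

\smallskip

\noindent\emph{The vector field.} Choose pairwise disjoint closed intervals $I_w\subset\,]0,\beta[$, for $w\in\cW$, of length $\beta/(2K)$. Choose also pairwise disjoint closed boxes $P_1,\dots,P_{N/2}$ in $\T^d$, each of measure $2(1-\eta)/N$. Slice every $C_i'$ into $K$ equal slabs labelled by $\cW$. Each slab has volume $(\ell/2)^n/(NK)$, which exceeds the volume of $P_l\times I_w$. So $P_l\times I_w$ can be sent, by an affine map that preserves volume and orientation, into the interior of the slab $w$ of $C_{w(l)}'$, where $w(l)$ is the $l^{\rm th}$ element of $w$. These images are pairwise disjoint. Composing the tubular chart with a diffeomorphism given by Lemma~\ref{le:boxes}, we get a volume preserving embedding $\Theta\colon\T^d\times[0,\beta]\to C$ such that
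\begin{equation}\label{eq:Theta}
\Theta(P_l\times I_w)\subset C_{w(l)}'\qquad\forall\,w\in\cW\quad\forall\,1\leqslant l\leqslant N/2.
\end{equation}
Let $\omega(r)=(r,r^2,\dots,r^d)$, and let $\zeta\in C_c^\infty(]0,\beta[)$ be equal to $1$ near all the intervals $I_w$. In the coordinates $\Theta$ we define
$$g_m^t(\theta,r)=\big(\theta+t\,\zeta(r)\,\omega(r),\ r\big),$$
and we extend this flow by the identity.

\smallskip

\noindent\emph{Persistent layers.} Let $f$ and $\iota$ be as in the statement, and use the coordinates $\iota\circ\Theta$. Write $A_w=\T^d\times I_w$, $F=f^p$ and $F'=(f')^p$. The tori $\{r=\text{const}\}$ bound regions in $\iota(C)$. So, by Lemma~\ref{le:exact}, $F'$ is exact on $A_w$ when $f'$ is close to $f$. The curve $t\omega$ satisfies the hypothesis of Theorem~\ref{thm:KAM}. Applying this theorem to the middle half of one interval $I_w$, we see that a neighborhood of $f$ is a KAM domain, with $A=A_w$. Thus $f\in\cK$.

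Now apply Theorem~\ref{thm:KAM} to short intervals at both ends of each $I_w$. We obtain two $F'$-invariant graphs, and they bound an $F'$-invariant region $A_w'\subset A_w$. These regions can be chosen so that $\Leb(A_w\setminus A_w')\to0$ as $f'\to f$. In particular, for $f'$ close to $f$,
\begin{equation}\label{eq:volume}
\Leb(A_w')\geqslant\frac{\beta}{4K}\qquad\forall\,w\in\cW.
\end{equation}

\smallskip

\noindent\emph{Statistics of the layers.} Define $\psi=(\psi_1,\dots,\psi_N)\colon M\to\R^N$ by
$$\psi_i(\iota(x))=\min\Big\{1,\ \frac{4m}{\ell}\,\dist(x,\R^n\setminus C_i)\Big\}$$
on $\iota(D)$, and by zero elsewhere. Then $\psi_i=1$ on $\iota(C_i')$ and $\|\psi\|_1\leqslant1$, where $\|\cdot\|_1$ is the sum norm of $\R^N$. For a probability measure $\mu$, put $\pi(\mu)=p\int\psi\,d\mu$. Every sum $\sum_i\pm\psi_i$ is $\Lambda m$-Lipschitz, whence
\begin{equation}\label{eq:Lip}
\|\pi(\mu)-\pi(\nu)\|_1\leqslant p\,\Lambda\,m\;\mathrm W_1(\mu,\nu).
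\end{equation}
Let $v_w\in\R^N$ be $2/N$ times the indicator vector of $w$. By the choice of $\cW$, one has $\|v_w-v_{w'}\|_1\geqslant1/2$ whenever $w\neq w'$. By \eqref{eq:Theta}, if $r\in I_w$ then $\overline\psi(r)$ is the sum of $(1-\eta)v_w$ and a vector of norm at most $\eta$. So $\|\overline\psi(r)-v_w\|_1\leqslant2\eta$.

The translation by $t\omega(r)$ is uniquely ergodic for all but countably many $r$. By dominated convergence, there is $L\in\N$ such that
$$\frac1{\Leb(A_w)}\int_{A_w}\Big\|\frac1L\sum_{i=0}^{L-1}\psi\circ F^i-v_w\Big\|_1\,d\Leb<3\eta\qquad\forall\,w\in\cW.$$
If $f'$ is close to $f$, these finitely many inequalities remain true with $F'$ and $A_w'$ in the place of $F$ and $A_w$. Moreover, the $f'$-orbit of a point of $A_w'$ meets $\iota(\overline C)$ only at times that are multiples of $p$. Thus, almost everywhere in $A_w'$, the vector $\pi(\mathrm e^{f'}(x))$ is the limit of the Birkhoff averages of $\psi$ under $F'$. This limit is the conditional expectation of the average of length $L$ with respect to the $F'$-invariant sets. By Jensen's inequality,
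\begin{equation}\label{eq:stat}
\frac1{\Leb(A_w')}\int_{A_w'}\big\|\pi(\mathrm e^{f'}(x))-v_w\big\|_1\,d\Leb(x)<3\eta\qquad\forall\,w\in\cW.
\end{equation}

\smallskip

\noindent\emph{Counting the measures.} Let $\mu_1,\dots,\mu_R$ be probability measures, with $R\leqslant K/2$. Each $\pi(\mu_i)$ is at distance less than $1/4$ from at most one of the vectors $v_w$. So there are at least $K/2$ elements $w\in\cW$ such that $\|\pi(\mu_i)-v_w\|_1\geqslant1/4$ for all $i$. For each of them, by \eqref{eq:stat}, the mean value over $A_w'$ of $\min_i\|\pi(\mathrm e^{f'}(x))-\pi(\mu_i)\|_1$ is at least $1/4-3\eta>1/5$. Using \eqref{eq:volume} and \eqref{eq:Lip}, we conclude that
$$\int_M\min_{1\leqslant i\leqslant R}\mathrm W_1\big(\mathrm e^{f'}(x),\mu_i\big)\,d\Leb(x)\geqslant\frac K2\cdot\frac\beta{4K}\cdot\frac1{5\,p\,\Lambda\,m}=\frac\beta{40\,p\,\Lambda\,m}.$$
Therefore the emergence of $f'$ at the scale $\beta/(50\,p\,\Lambda\,m)$ is greater than $K/2$. Finally, $K/2\geqslant e^{N/20}$ for large $m$.
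\end{proof}

\subsection{The generic set of families}

The passage from spots to generic families is contained in the next lemma, which will also serve for Theorem~\ref{thm:B}.

\begin{lemma}\label{le:Baire}
Let $\cO\subset\Diff$ be open and $p_0\in\N$. Assume that, whenever a family has a block of rank zero and period at least $p_0$ over $V$, and $Q\subset V$ is compact, there are arbitrarily small perturbations inside the block after which $f_a\in\cO$ for all $a\in Q$. Then the families with values in $\cO$ form an open and dense subset of $\cK_\cP$.
\end{lemma}

\begin{proof}
For any compact $Q\subset\cP$ and open $\mathcal U\subset\Diff$, the condition ``$f_a\in\mathcal U$ for all $a\in Q$'' is open in the space of families. This proves the openness.

Given a family in $\cK_\cP$, cover $\cP$ by compact sets $Q_1,\dots,Q_l$, each of which is sent into a single KAM domain. The same is true for nearby families. Apply Corollary~\ref{cor:spots} to $Q_1$, and split $Q_1$ into compact sets over which the resulting blocks are defined. Then use the assumption in these blocks, one after the other. The blocks not yet treated are unaffected, and each perturbation can be taken so small that it preserves the open conditions already obtained. Thus we achieve $f_a\in\cO$ for all $a\in Q_1$. Repeating this for $Q_2,\dots,Q_l$, with the same precaution, we get the denseness.
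\end{proof}

For $j\in\N$, let $\cO_j$ be the interior of
$$\Big\{f\in\Diff\colon\ \log\cE(f)(\vep)>j\,\gamma(\vep)\,\vep^{-n}\ \text{ for some }0<\vep<1/j\Big\}.$$
We claim that $\cO_j$ satisfies the assumption of Lemma~\ref{le:Baire}. Let $(\iota_a)_{a\in V}$ be a block of rank zero and period $p$, and let $Q\subset V$ be compact. Fix $C$ and $\beta$ as above, and a constant $\Lambda$ which is valid for all the embeddings $\iota_a$ with $a\in Q$. If $\vep_m=\beta/(50\,p\,\Lambda\,m)$, then $m^n/20=c\,\vep_m^{-n}$ for a constant $c>0$ independent of $m$. So we may fix a large even $m$ such that $\vep_m<1/j$ and $j\,\gamma(\vep_m)<c$.

Take $\chi\in C_c^\infty(V)$ equal to $1$ on $Q$, and perturb inside the block by $h_a=g_m^{t\chi(a)}$. This perturbation tends to zero with $t$. By Proposition~\ref{prop:emergence}, for every $t\neq0$ the new family satisfies $f_a\in\cO_j$ for all $a\in Q$. This proves the claim.

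Consequently,
$$\mathfrak R=\bigcap_{j\in\N}\Big\{(f_a)_{a\in\cP}\in\cK_\cP\colon\ f_a\in\cO_j\quad\forall\,a\in\cP\Big\}$$
is Baire generic in $\cK_\cP$, and its families satisfy the estimate stated in Theorem~\ref{thm:A}.

\subsection{The closure of $\cK$}

Suppose that $f$ has a periodic spot, as is the case for the identity. Choose a volume preserving chart inside the spot and perturb there by $g_m^t$. By Proposition~\ref{prop:emergence}, the perturbed map lies in $\cK$ for every $t\neq0$. Thus $f$ belongs to the closure of $\cK$, and in particular $\cK$ is nonempty.

Suppose now that $f$ has a Diophantine torus $T$ of period $p$, and let $\cP$ be a point. As $f^p(T)=T$, the map $f^p$ is exact near $T$. So Proposition~\ref{prop:tube} applies and, followed by $d$ applications of Proposition~\ref{prop:rank}, it shows that $f$ is a limit of diffeomorphisms with a periodic spot. Hence $f$ also belongs to the closure of $\cK$. This completes the proof of Theorem~\ref{thm:A}.

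\smallskip

Since the boundary of the open set $\cK$ is nowhere dense, we also obtain a dichotomy in the whole space.

\begin{corollary}
A Baire generic element of $\Diff$ either has no Diophantine torus of codimension one, or has emergence of maximal order $n$.
\end{corollary}

\section{Proof of Theorem~\ref{thm:B}}

For $j\in\N$, let $\cO_j'$ be the set of $f\in\Diff$ which have, for some $q\geqslant j$, at least $N_q$ hyperbolic periodic points of minimal period $q$. This set is open. We will verify the assumption of Lemma~\ref{le:Baire} with $p_0=j$.

Consider a block $\iota_a\colon D\to M$ of rank zero and period $q\geqslant j$ over $V$, and a compact set $Q\subset V$. Choose $N_q$ pairwise disjoint closed balls in $D$. On the ball with center $x_i$, take the divergence free field
$$x\mapsto\operatorname{diag}(n-1,-1,\dots,-1)\,(x-x_i).$$
Its contraction with the volume form is closed, so it has a primitive on that ball. Cutting off these primitives away from the centers, we get a compactly supported divergence free field on $D$ with $N_q$ hyperbolic zeros. Let $g^t$ be its flow, and perturb inside the block by $g^{t\chi(a)}$, where $\chi\in C_c^\infty(V)$ equals $1$ on $Q$. For every $t\neq0$ and $a\in Q$, the points $\iota_a(x_i)$ are hyperbolic periodic points of minimal period $q$ of the perturbed map. The perturbation tends to zero with $t$, as required.

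By Lemma~\ref{le:Baire}, the families with values in $\cO_j'$ form an open and dense subset of $\cK_\cP$. The intersection of these subsets over $j\in\N$ is Baire generic, and each of its families has the property claimed in Theorem~\ref{thm:B}.

\end{document}
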